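\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ut}{\widetilde{\mathrm{U}}}
\newcommand{\fin}{\mathrm{f}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
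\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Freeness in low weight]{Algebras of Modular Forms on Complex Balls are Free in Low Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The graded algebra of modular forms on an $n$-dimensional complex ball is rarely free, and its structure has been known only in small dimensions. In this paper, we determine it in every dimension in all weights up to about $n/2$. We first prove that, over any imaginary quadratic field and for any congruence subgroup, every modular form of weight at most $n/2-3$ is a polynomial in unary theta series. We then prove that, for a unimodular Hermitian lattice over a field of odd discriminant, the algebra of modular forms with characters is free in this range. Its generators are explicit theta series attached to the indecomposable positive definite unimodular lattices. The same holds for the discriminant kernel of any lattice, in a range shortened by half the length of the discriminant group. This is an analogue of Freitag's theorem on stable Siegel modular forms, although the ball carries no non-constant singular forms. As an application, the dimension of the space of modular forms of a fixed weight is eventually periodic in $n$.
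\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Generators and relations for the graded algebra $M_*(\Gamma)$ of modular forms are coordinates and equations for the Baily--Borel compactification of an arithmetic variety. The best situation is that there are no relations. On complex balls this happens in a number of small dimensions, where the generators are often theta constants or Borcherds products; see for instance \cite{Sh88,WW}.

Such examples are exceptional. For $\mathrm{O}^+(2,n)$, Vinberg and Schwarzman \cite{VS17} excluded free algebras when $n>10$, and Li and Wang \cite{LW} proved a finiteness theorem for $n\ge 3$. For $\U(1,n)$, Wang and Williams \cite{WW} conjectured a bound on the dimension. Maeda and Ohara \cite{MO} then proved, for fields of odd discriminant, that only finitely many lattices up to scaling give a free algebra with $n>2$, and that none does when $n>154$.

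These theorems leave open what the algebra is when $n$ is large. For Siegel modular forms, there is a classical answer in low weight. A form whose weight is less than half the genus is singular, meaning that its Fourier expansion is supported on degenerate matrices. Freitag \cite{Fr77} showed that such forms of level one are theta series. In this range the algebra is the polynomial ring on the theta series of the indecomposable even unimodular lattices. The ball has rank one, so singular forms say nothing about it, however large $n$ is.

In this paper, we prove that the conclusion of Freitag's theorem nevertheless holds on the ball, up to half the canonical weight apart from an additive constant. The algebras shown to be non-free in \cite{MO} thus include families that agree with a polynomial ring in a range of weights tending to infinity.

We now fix the setting. Let $E$ be an imaginary quadratic field of discriminant $-D$, and let $L$ be a Hermitian $\cO_E$-lattice of signature $(1,n)$ whose form $\langle\ ,\ \rangle$ takes values in $\cO_E$. Put $V=L\otimes\bQ$. The ball $\bB^n$ is the set of positive lines in $V_\bR$. A \emph{modular form of weight $k$} for a subgroup $\Gamma<\U(L)$ of finite index is a $\Gamma$-invariant holomorphic function on the cone of positive vectors that is homogeneous of degree $-k$. These forms make up the space $M_k(\Gamma)$, and $M_*(\Gamma)=\bigoplus_k M_k(\Gamma)$.

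\section{Main results}

\subsection{Modular forms of low weight}

Every positive definite Hermitian space $W$ over $E$ gives holomorphic theta series on $\bB^n$, of weights at least $\dim W$; see Subsection~\ref{ss:holtheta}. We call them \emph{unary} if $\dim W=1$. In classical terms, the unary theta series come from the theta functions with rational characteristics on the abelian varieties parametrised by $\bB^n$. They are the derivatives at the origin in the direction of the positive line, and the $d$-th derivative has weight $d+1$.

\begin{thm}\label{thm:A}
Let $E$ be any imaginary quadratic field and $\Gamma<\U(L)$ any congruence subgroup. If $k\le n/2-3$, then every element of $M_k(\Gamma)$ is a sum of theta series attached to positive definite spaces of dimension at most $k$. In particular, it is a polynomial in unary theta series.
\end{thm}

\subsection{Freeness in low weight}\label{ss:mainfree}

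Assume now that $D$ is odd. Let $\Ut(L)$ be the discriminant kernel, that is, the subgroup of $\U(L)$ acting trivially on $L^\vee/L$. The generators will be modular forms with characters for this group. To absorb the characters, let $C_p$ be the closed commutator subgroup of $\Ut(L_p)$, and put
\[
\Gamma_L=\{\gamma\in\U(L)\mid \gamma\in C_p\text{ for every prime }p\}.
\]
This is a normal congruence subgroup of $\Ut(L)$ with finite abelian quotient. Let $\lambda(L)$ be the minimal number of generators of the $\cO_E$-module $L^\vee/L$, and put
\[
r(L)=\left\lfloor\frac{n-\lambda(L)}{2}\right\rfloor .
\]

Let $K$ be a positive definite unimodular Hermitian $\cO_E$-lattice of rank $j$, not necessarily free as a module. In Subsection~\ref{ss:global} we define a graded representation $\cS(K)$ of the finite group $\U(K)$. It is the tensor product of two factors:
\begin{itemize}
\item a polynomial ring in $j$ variables, on which $\U(K)$ acts faithfully and linearly, with degree $d$ placed in weight $j+d$;
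\item a representation of dimension $|L^\vee/L|^{j/2}$, which is a character if $L$ is unimodular.
\end{itemize}
Each element of $\cS(K)$ has a theta series in $M_*(\Gamma_L)$. Let
\[
\cG_L=\bigoplus_{K}\cS(K)^{\U(K)},
\]
where $K$ runs over the isometry classes of such lattices that are \emph{indecomposable}.

\begin{thm}\label{thm:B}
Let $D$ be odd. The homomorphism of graded algebras
\[
\Sym(\cG_L)\longrightarrow M_*(\Gamma_L)
\]
defined by theta series is bijective in every weight $k\le r(L)-3$. For unimodular $L$, this is the range $k\le n/2-3$.
\end{thm}

\begin{rmk}
The theta series coming from $K$ are modular for $\Ut(L)$, with a character depending on $K$. So if $\Gamma_L<\Gamma<\Ut(L)$ and $k\le r(L)-3$, a basis of $M_k(\Gamma)$ is given by those monomials of weight $k$ in the generators whose character is trivial on $\Gamma$. For unimodular $L$ this covers $\SU(L)$ and $\U(L)$.
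\end{rmk}

We briefly describe the proofs. The archimedean zeta integral of a cusp form of low weight has a pole far to the right. This forces a large block in the Arthur parameter, and hence a non-zero theta lift to a Hermitian space $W$ of small dimension. An identity in the Fock model shows that a square-integrable lift can be non-zero only if $W$ is positive definite. Forms that are not cuspidal are reduced to this situation by multiplying them by a cuspidal theta series of weight two. This gives Theorem~\ref{thm:A}. For Theorem~\ref{thm:B}, we use the fact that $L$ splits many hyperbolic planes at each prime, although its Witt index is one. Their unipotent groups replace the missing Fourier expansion. They show both that only unimodular lattices contribute and that the resulting theta series are linearly independent.

\begin{rmk}
We summarise the earlier work on which we draw.
\begin{enumerate}
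\item Freitag's theory was extended to automorphic forms of low rank by Howe \cite{Ho81} and Li \cite{Li97}. These results need a large rational isotropic subspace. Lemma~\ref{lem:local} is a local version of Freitag's argument with maximal lattices, and is close to Howe's description of unramified vectors in the Weil representation \cite[Chapitre~5]{MVW}.
\item The route from a large block in the Arthur parameter to a theta lift is that of Bergeron, Millson and M{\oe}glin \cite{BMM}, who treated the cohomology of compact ball quotients in low degree. The representations considered here are not cohomological. Obtaining a zero of an $L$-function from a pole of its archimedean factor is an idea used by Luo, Rudnick and Sarnak \cite{LRS}.
\item Arthur's multiplicity formula has been used to construct cusp forms of small weight in the study of Kodaira dimension; see \cite{HM} and the references there.
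\item We use Mok's classification \cite{Mok} only through the weak transfer of Chen and Zou \cite{CZ}. The results that Mok assumed are supplied by \cite{AGIKMS} and \cite{HD}.
\end{enumerate}
We make no claim in weights above $n/2$. In particular, our theorems do not decide which algebras are free in all weights.
\end{rmk}

\subsection{Organisation of the paper}

Section~\ref{sec:theta} sets up theta series on the ball. Theorem~\ref{thm:A} is proved in Section~\ref{sec:span}, and Theorem~\ref{thm:B} in Section~\ref{sec:free}. Section~\ref{sec:app} gives applications to dimensions and to the number of generators.

\section*{Notation and conventions}

Hermitian forms are linear in the first variable. We write $G=\U(V)$ and $G^1=\SU(V)$, and $[H]=H(\bQ)\backslash H(\bA)$ for an algebraic group $H$ over $\bQ$. We put $\cO_p=\cO_E\otimes\bZ_p$. The standard character of $\bA/\bQ$ is denoted by $\psi$, and $\delta$ is a square root of $-D$, so that $\delta$ generates the different. We fix $o\in V_\bR$ with $\langle o,o\rangle=1$. It determines a maximal compact subgroup $\U(1)\times\U(n)$ of $G(\bR)$. Since the theorems are trivial in weight zero, we assume $k\ge 1$ and $n\ge 8$ in the proofs.

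\section{Theta series on complex balls}\label{sec:theta}

\subsection{Adelic modular forms}

Let $\cA_k$ be the space of functions $\phi$ on $[G]$ that are right invariant under an open subgroup of $G(\bA_\fin)$ and satisfy
\[
\phi(g_\infty g_\fin)=F_{g_\fin}(g_\infty o),
\]
where each $F_{g_\fin}$ is holomorphic and homogeneous of degree $-k$. It is an admissible representation of $G(\bA_\fin)$. The functions $F_1$ are exactly the modular forms of weight $k$ for congruence subgroups, and $F_1$ is determined by the restriction of $\phi$ to $G^1(\bR)$.

Fix a non-zero isotropic vector $x_0\in V$. Let $N$ be the unipotent radical of the stabiliser of $Ex_0$. For $t>0$, let $a(t)\in G(\bR)$ be the element of the split centre of a Levi subgroup that multiplies $x_0$ by $t$. Its modulus on $N$ is $t^{2n}$. The constant term of a modular form along $N$ is a multiple of $\langle\,\cdot\,,x_0\rangle^{-k}$, so
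\begin{equation}\label{eq:const}
\phi_N(a(t)g)=t^k\phi_N(g)\qquad(\phi\in\cA_k).
\end{equation}
In particular, $\cA_k\subset L^2([G])$ for $k<n$.

\subsection{The Weil representation}

We refer to \cite{MVW,Ku94,KV78} for the facts recalled here. Let $W$ be a Hermitian space over $E$ of dimension $j$ and signature $(j_+,j_-)$. The Hermitian space $V\otimes_EW$ carries the symplectic form $B(x,y)=\Tr_{E/\bQ}(\langle x,y\rangle/\delta)$. We write $\rho$ for its Heisenberg representation, so that
\[
\rho(x)\rho(y)=\psi(\tfrac12B(x,y))\rho(x+y),
\]
and $\omega=\omega_W$ for the Weil representation of $G(\bA)\times\U(W)(\bA)$. The latter depends on a splitting. Changing the splitting over $G$ twists $\omega$ by an arbitrary automorphic character of the determinant, and does not affect $G^1(\bA)$.

We realise these representations on automorphic functions on the Heisenberg group, and put
\[
\theta_\varphi(g,h)=(\omega(g,h)\varphi)(1),\qquad \theta_\varphi(g)=\theta_\varphi(g,1).
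\]
In this model, rational isometries act by substitution, and the isomorphism $\omega_W\otimes\omega_{W'}\cong\omega_{W\oplus W'}$ is multiplication of functions. Hence $\theta_{\varphi\otimes\varphi'}=\theta_\varphi\theta_{\varphi'}$ on $G^1(\bA)$, and a permutation of equal summands permutes the tensor factors without any sign.

We take $\varphi$ in $\cF\otimes\omega_\fin$, where
\[
\cF=\bC[z_{ia},w_{ib}]\qquad(0\le i\le n,\ 1\le a\le j_+,\ 1\le b\le j_-)
\]
is the Fock model. The adjoint of multiplication by a variable is differentiation with respect to it. Put $R_{ab}=\sum_{i=1}^nz_{ia}w_{ib}$. With the variables suitably normalised, the operators
\begin{align*}
X_i&=\sum_a z_{ia}z_{0a}+\sum_b\frac{\partial^2}{\partial w_{ib}\,\partial w_{0b}}\qquad(1\le i\le n),\\
Y_{ab}&=R_{ab}+\frac{\partial^2}{\partial z_{0a}\,\partial w_{0b}}
\end{align*}
and their adjoints come from the complexified Lie algebras of $G(\bR)$ and of $\U(W)(\bR)$ respectively. We choose the sign of $\delta$ so that the $X_i^*$ are the Cauchy--Riemann operators, which annihilate $\cA_k$.

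Let $\cF[k]$ be the subspace on which $\mathrm{S}(\U(1)\times\U(n))$ acts by the same character as on $\cA_k$. The group $\SU(n)$ acts on the vectors $(z_{ia})_{i\ge1}$ and $(w_{ib})_{i\ge1}$ by the standard representation and its dual. For $j<n$, classical invariant theory therefore shows that $\cF[k]$ is spanned by the products of a monomial in the $R_{ab}$, a monomial of degree $d$ in the $z_{0a}$, and a monomial of degree $e$ in the $w_{0b}$, subject to
\begin{equation}\label{eq:weight}
d-e+j_+-j_-=k.
\end{equation}

We also use the Siegel--Weil formula in the convergent range \cite{We65}. If $j<n$, then $\theta_\varphi\in L^2([G])$, and its norm depends continuously on the smooth vector $\varphi$. If moreover $W$ is definite and $2j<n+1$, we have the Rallis inner product formula (see \cite[\S2]{Li92})
\begin{equation}\label{eq:rallis}
\int_{[G]}\theta_\varphi(g)\overline{\theta_{\varphi'}(g)}\,dg=c\sum_{h\in\U(W)(\bQ)}(\omega(h)\varphi,\varphi'),
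\end{equation}
where $c>0$ and the sum converges absolutely.

\subsection{Holomorphic theta series}\label{ss:holtheta}

For positive definite $W$, put
\[
\cS(W)=\bC[z_{01},\dots,z_{0j}]\otimes\omega_\fin,
\]
and let $\cS_k(W)$ be the part of degree $k-j$. For $j<n$ it equals $\cF[k]\otimes\omega_\fin$. The $X_i^*$ annihilate it. So for $\varphi\in\cS_k(W)$ and a suitable splitting, $\theta_\varphi$ lies in $\cA_k$. The corresponding modular form $F_1$ is the \emph{theta series} of $\varphi$.

Since $\cS(W\oplus W')=\cS(W)\otimes\cS(W')$ and every $W$ is a sum of lines, every theta series is a polynomial in unary ones. We write $\cT_k\subset\cA_k$ for the span of those $\theta_\varphi$ with $\varphi\in\cS_k(W)$ that lie in $\cA_k$, for all $W$ and all splittings. It is stable under $G(\bA_\fin)$.

\begin{lemma}\label{lem:cusp}
There is a non-zero cusp form $\vartheta\in\cA_2$ of the form $\theta_\varphi$ with $\dim W=1$.
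\end{lemma}

\begin{proof}
Take $\varphi=z_{01}\otimes\varphi_\fin$. In a Schr\"odinger model, $\theta_\varphi(1)=\sum_x\varphi_\infty(x)\varphi_\fin(x)$. This is non-zero if $\varphi_\fin$ is the characteristic function of a sufficiently sparse lattice coset through a rational point where $\varphi_\infty\neq0$.

In the mixed model attached to $x_0$, the theta function is a sum over $w\in W$, and only isotropic $w$ contribute to its constant term along $N$. As $W$ is definite, only $w=0$ remains, and $a(t)$ acts on this term by $t^{\dim W}=t$. By \eqref{eq:const} it also acts by $t^2$. Hence the constant term vanishes.
\end{proof}

\section{Modular forms of low weight}\label{sec:span}

Let $\phi\in\cA_k$ with $k<n$, and let $\dim W<n$. The \emph{lifts} of $\phi$ to $W$ are the functions
\[
\Theta_\varphi(h)=\int_{[G]}\theta_\varphi(g,h)\overline{\phi(g)}\,dg
\]
on $[\U(W)]$. The integral converges and is continuous in $\varphi$ by the Cauchy--Schwarz inequality, so the lifts have uniform moderate growth. We say that $\phi$ \emph{lifts to $W$} if some $\Theta_\varphi$ is non-zero for some splitting.

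\subsection{Cusp forms lift to small spaces}

Let $\pi$ be an irreducible cuspidal representation of $G(\bA)$, and let $S$ be a sufficiently large finite set of places. We use the following three results.

\begin{enumerate}
\item[(I)] \cite[Theorem~2.1]{CZ}. There are conjugate self-dual cuspidal representations $\mu_i$ of $\GL_{m_i}(\bA_E)$ and integers $d_i\ge1$ with $\sum m_id_i=n+1$ such that, for every Hecke character $\eta$ of $E$,
\[
L^S(s,\pi\times\eta)=\prod_i\prod_{a=0}^{d_i-1}L^S\!\left(s-\tfrac{d_i-1}{2}+a,\ \mu_i\times\eta\right).
\]
For unitary $\eta$, the function $L^S(s,\mu_i\times\eta)$ has no zero in $\operatorname{Re}s\ge1$ \cite{JS76}.

\item[(II)] \cite{PSR,Li92,Ta99}. Let $\eta$ be a unitary Hecke character trivial on $\bR_{>0}$. Let $\Phi_s$ be a factorisable flat section of the Siegel degenerate principal series of $\U(V\oplus-V)$ induced from $\eta|\cdot|_E^s$. For factorisable $\phi\in\pi$, the doubling integral of the Eisenstein series of $\Phi_s$ against $\phi\otimes\overline\phi$ equals
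\[
\frac{L^S(s+\frac12,\pi\times\eta)}{b^S(s)}\prod_{v\in S}Z_v(s),\qquad
Z_v(s)=\int_{G(\bQ_v)}\Phi_{s,v}(g,1)(\pi_v(g)\phi_v,\phi_v)\,dg.
\]
Here $b^S(s)$ is an Euler product that converges absolutely for $\operatorname{Re}s>0$. If $\eta$ is not conjugate self-dual, the Eisenstein series is holomorphic in that half-plane.

\item[(III)] \cite[Theorem~3.1]{JW16}. Let $\chi$ be a conjugate self-dual Hecke character. If $L^S(s,\pi\times\chi)$ has a pole at $s=(d+1)/2$ with $d\ge1$, then $\pi$ has a non-zero theta lift, for a suitable splitting, to a Hermitian space of dimension at most $n+1-d$.
\end{enumerate}

\begin{prop}\label{prop:pole}
Let $2k\le n-2$, and let $0\ne\phi\in\cA_k$ generate an irreducible cuspidal representation $\pi$. Then $\phi$ lifts to a Hermitian space of dimension at most $k+1$.
\end{prop}

\begin{proof}
The vectors of $\pi$ all of whose lifts to a given space vanish form a subrepresentation. So we may assume that $\phi$ is factorisable.

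Put $A(g)=\langle go,o\rangle$ for $g\in G(\bR)$. The matrix coefficient of $\phi_\infty$ is a holomorphic function of $go$, homogeneous of degree $-k$ and invariant under $\U(n)$. It is therefore a positive multiple of $A(g)^{-k}$. For a suitable character $\eta_\infty$ of $\bC^\times/\bR_{>0}$, there is a section of scalar type, given by powers of the factor of automorphy and its conjugate, with
\[
\Phi_{s,\infty}(g,1)=\bigl(A(g)/|A(g)|\bigr)^k\,|A(g)|^{-2s-n-1}.
\]
In the variable $u=|A(g)|^2$, the radial part of the Haar measure is $(u-1)^{n-1}du$. Up to a positive constant,
\[
Z_\infty(s)=\int_1^\infty u^{-s-\frac{n+1+k}{2}}(u-1)^{n-1}du=\frac{(n-1)!\,\Gamma(s-s_0)}{\Gamma(s-s_0+n)},\qquad s_0=\frac{n-k-1}{2}.
\]
This has a pole at $s_0>0$.

Choose $\eta$ with this archimedean component. After a twist of finite order, $\eta$ is not conjugate self-dual. At each finite $v\in S$, take $\Phi_{s,v}(g,1)$ to be the characteristic function of a small open subgroup, so that $Z_v$ is a non-zero constant. The product in (II) is holomorphic at $s_0$, and hence
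\[
L^S\!\left(\tfrac{n-k}{2},\pi\times\eta\right)=0.
\]
If all $d_i\le n-k-1$, then every factor in (I) is evaluated at a point of real part at least $1$, which is impossible. So the largest of the $d_i$, say $d_1$, is at least $n-k$. Since $2(n-k)>n+1$, we have $m_1=1$.

Now take $\chi=\mu_1^{-1}$ and $s=(d_1+1)/2$ in (I). One factor is the zeta function of $E$ at $1$, and none vanishes. So $L^S(s,\pi\times\chi)$ has a pole there, and (III) gives a space of dimension at most $n+1-d_1\le k+1$.
\end{proof}

\subsection{Descent to a definite space}

The space in Proposition~\ref{prop:pole} may be indefinite. The next lemma shows that such a space cannot be the first occurrence.

\begin{lemma}\label{lem:fock}
Assume that $j<n$ and $1\le j_-<n-k$. Let $\Theta$ be a linear map from $\cF$ to an inner product space on which the Lie algebra of $\U(W)(\bR)$ acts by skew-Hermitian operators. If $\Theta$ is equivariant and vanishes on $\sum_iX_i\cF$, then it vanishes on $\cF[k]$.
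\end{lemma}

\begin{proof}
The operators $Y_{ab}$ and $Y_{ab}^*$ preserve $\cF[k]$. Up to terms of lower degree, they are multiplication by $R_{ab}$ and by $z_{0a}w_{0b}$. Under these operators, $\cF[k]$ is therefore generated by monomials $P$ that involve only the $z_{0a}$ or only the $w_{0b}$. It suffices to show that $\Theta(P)=0$ for these.

Let $d$ be the degree of $P$ in the $z_{0a}$, and $m$ its degree in $w_{01}$. Put $Q=\sum_aR_{a1}z_{0a}w_{01}P$. Since $Y_{a1}^*P=z_{0a}w_{01}P$, we compute
\begin{align*}
\sum_aY_{a1}Y_{a1}^*P&=Q+(j_++d)(m+1)P,\\
\sum_{i=1}^nX_i(w_{i1}w_{01}P)&=Q+n(m+1)P.
\end{align*}
Subtract, apply $\Theta$, and pair with $\Theta(P)$. This gives
\[
\sum_a\|Y_{a1}^*\Theta(P)\|^2=(j_++d-n)(m+1)\|\Theta(P)\|^2.
\]
By \eqref{eq:weight}, the number $j_++d$ equals $j_+$ or $k+j_-$, and both are less than $n$. Hence $\Theta(P)=0$.
\end{proof}

\begin{prop}\label{prop:descent}
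Suppose that $\phi\in\cA_k$ lifts to a space $W$ with $j<n$ and $k+j_-<n$. Assume that $\phi$ is cuspidal or that $j_-\le1$. Then $\phi$ is not orthogonal to $\cT_k$.
\end{prop}

\begin{proof}
Keep the splitting character on $G$, and replace $W$ by the smallest space in its Witt tower to which $\phi$ lifts. The hypotheses are preserved. We claim that all $\Theta_\varphi$ are square-integrable. This is clear if $W$ is anisotropic. If $\phi$ is cuspidal, the lifts are cuspidal by the tower property \cite{Ra84,Wu13}.

In the remaining case, $W$ is the sum of a hyperbolic plane and a definite space $W_0$ of dimension $j-2$. Define $N'$ and $a'(t)$ for $\U(W)$ as we defined $N$ and $a(t)$ for $G$. The modulus of $a'(t)$ is $t^{2(j-1)}$. We compute the constant term of $\Theta_\varphi$ along $N'$.

In the mixed model, $\varphi$ is a Schwartz function on $V(\bA)$ with values in $\omega_{W_0}$. The theta function is a sum over $x\in V$, and
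\[
(\omega(g,a'(t))\varphi)(x)=t^{n+1}\omega_{W_0}(g)\varphi(tg^{-1}x).
\]
Integration over the centre of $N'$ leaves the terms with $\langle x,x\rangle=0$. The term $x=0$ contributes a lift of $\phi$ to $W_0$, which vanishes by minimality. The other $x$ form the single orbit $G(\bQ)x_0$. On the term $x_0$, the rest of $N'$ acts through $\rho(x_0\otimes w)$ with $w\in W_0(\bA)$. Integration over these elements extracts the term $w=0$ of the theta function of $\varphi(x_0)$, in the mixed model of $\omega_{W_0}$ attached to $x_0$. Call this term $\Lambda(\varphi)$. It is invariant under $N(\bA)$, and
\begin{equation}\label{eq:Lambda}
\Lambda(\omega(a(t),a'(t))\varphi)=t^{(n+1)+(j-2)}\Lambda(\varphi).
\end{equation}
Let $J$ be the stabiliser of $x_0$. Unfolding gives
\[
(\Theta_\varphi)_{N'}(h)=\int_{J(\bQ)N(\bA)\backslash G(\bA)}\Lambda(\omega(g,h)\varphi)\,\overline{\phi_N(g)}\,dg.
\]
By the Iwasawa decomposition this is a Tate integral, which converges absolutely because $j+k<2n$. Substitute $a(t)g$ for $g$, which multiplies the measure by $t^{-2n}$, and use \eqref{eq:const} and \eqref{eq:Lambda}. We obtain
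\[
(\Theta_\varphi)_{N'}(a'(t)h)=t^{(j-1)-(n-k)}(\Theta_\varphi)_{N'}(h).
\]
Since $k<n$, the constant term is square-integrable on a Siegel set. Its difference from $\Theta_\varphi$ decreases rapidly there \cite[\S I.2]{MW95}. This proves the claim.

Fix $\varphi_\fin$. The map $\varphi_\infty\mapsto\Theta_{\varphi_\infty\otimes\varphi_\fin}$ vanishes on $X_i\cF$, because $X_i^*\phi=0$. It also factors through the projection onto $\cF[k]$. If $j_-\ge1$, it is therefore zero by Lemma~\ref{lem:fock}, contrary to the choice of $W$.

So $W$ is positive definite, and $\Theta_\varphi(h)\neq0$ for some $h$ and some $\varphi\in\cS_k(W)$. Then $\omega(h)\varphi\in\cS_k(W)$, and $\theta_{\omega(h)\varphi}$ is not orthogonal to $\phi$. It must transform under $\U(1)\times\U(n)$ as $\phi$ does, so it belongs to $\cT_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

First let $2k\le n-2$. The cusp forms in $\cA_k$ orthogonal to $\cT_k$ form a $G(\bA_\fin)$-module. If it were non-zero, it would contain a vector generating an irreducible cuspidal representation. By Proposition~\ref{prop:pole}, this vector lifts to a space with $j\le k+1$, and then $k+j_-\le 2k+1<n$. This contradicts Proposition~\ref{prop:descent}. Hence no non-zero cusp form in $\cA_k$ is orthogonal to $\cT_k$.

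Now let $2k\le n-6$, and let $0\neq\phi\in\cA_k$ be arbitrary. Take $\vartheta$ as in Lemma~\ref{lem:cusp}, attached to a line $W_1$. After translating it by an element of $G(\bA_\fin)$, we have $\vartheta\phi\neq0$. This is a cusp form of weight $k+2$, and $2(k+2)\le n-2$. So there are a positive definite space $W$ with $\dim W\le k+2$ and a vector $\varphi\in\cS_{k+2}(W)$ such that
\[
\int_{[G]}\theta_\varphi(g)\,\overline{\vartheta(g)}\ \overline{\phi(g)}\,dg\neq0.
\]
The product $\theta_\varphi\overline\vartheta$ is a theta function for $W\oplus(-W_1)$. Thus $\phi$ lifts to a space with $j_-=1$ and $j\le k+3<n$. By Proposition~\ref{prop:descent}, $\phi$ is not orthogonal to $\cT_k$.

A submodule of an admissible unitary representation whose orthogonal complement is zero is the whole space. Hence $\cT_k=\cA_k$, and restriction to $G^1(\bR)$ gives the theorem. \qed

\section{Freeness in low weight}\label{sec:free}

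In this section, $D$ is odd and $r=r(L)\ge3$. The group $C_p$ is open in $G^1(\bQ_p)$, and equals $\SU(L_p)$ for almost all $p$. So $C=\prod_pC_p$ is open in $G^1(\bA_\fin)$, and $\Gamma_L$ is dense in $C$ by strong approximation.

\subsection{Local computation}\label{ss:local}

Fix a prime $p$ and a Hermitian space $W_p$ of dimension $j$, with Weil representation $\omega_p$. Since $D$ is odd, $\cO_p$ has the basis $1,(1+\delta)/2$, and therefore
\begin{equation}\label{eq:parity}
\Tr(\alpha)\equiv\Tr(\alpha/\delta)\pmod{2\bZ_p}\qquad(\alpha\in\cO_p).
\end{equation}
Let $K\subset W_p$ be a unimodular lattice. By \eqref{eq:parity}, the operators $\psi(\frac12\langle y,y\rangle)\rho(y)$ for $y\in L_p\otimes K$ form a representation of $L_p\otimes K$. Let $\omega_p(K)$ be its space of fixed vectors. By the Stone--von Neumann theorem, this space has dimension $|L_p^\vee/L_p|^{j/2}$, and is irreducible under the $\rho(x)$ with $x\in L_p^\vee\otimes K$.

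\begin{lemma}\label{lem:scalar}
The group $\Ut(L_p)$ acts on $\omega_p(K)$ by a character. In particular, $C_p$ acts trivially.
\end{lemma}

\begin{proof}
Let $g\in\Ut(L_p)$; it preserves $\omega_p(K)$. For $x\in L_p^\vee\otimes K$, put $y=gx-x\in L_p\otimes K$. Then $\langle y,y\rangle=-\Tr\langle x,y\rangle\equiv B(x,y)$ modulo $2$. Hence $\rho(gx)=\psi(-\frac12B(x,y))\rho(x)\rho(y)$ agrees with $\rho(x)$ on $\omega_p(K)$. So $g$ commutes with all these $\rho(x)$, and Schur's lemma applies.
\end{proof}

The unimodular Jordan component of $L_p$ has rank at least $n+1-\lambda(L)\ge2r+1$. As $p$ is odd or unramified, it splits $r$ hyperbolic planes \cite{Ja62}. Write
\[
L_p=\bigoplus_{i=1}^r(\cO_pe_i+\cO_pf_i)\oplus L_0,
\]
with $e_i,f_i$ isotropic and $\langle e_i,f_i\rangle=1$. In the corresponding mixed model, $\omega_p$ consists of the locally constant compactly supported functions of $x=(x_1,\dots,x_r)\in W_p^r$, with values in the Weil representation $(\omega_0,\rho_0)$ attached to $L_0\otimes W_p$. We have
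\begin{equation}\label{eq:lattice}
\omega_p(K)=\mathbf 1_{K^r}\otimes\omega_0(K).
\end{equation}
Let $T(x)=(\langle x_i,x_l\rangle)_{i,l}$ be the Gram matrix. Let $U$ be the unipotent radical of the stabiliser of the span of the $e_i$. The following formulas are standard.
\begin{enumerate}
\item[(a)] The group $\GL_r(E\otimes\bQ_p)$ acts by linear substitution in $x$, times a scalar that is $1$ on $\SL_r$.
\item[(b)] The centre of $U$ acts by multiplication by the additive characters of $T(x)$, and all characters occur.
\item[(c)] For $v\in L_0$, the element $u\mapsto u+\langle u,e_i\rangle v-\langle u,v\rangle e_i-\frac{1+\delta}{2}\langle v,v\rangle\langle u,e_i\rangle e_i$ of $U$ acts on the value at $x$ by $\psi(\pm\frac12\langle y,y\rangle)\rho_0(\pm y)$, where $y=v\otimes x_i$.
\item[(d)] The involution $s_i$ exchanging $e_i$ and $f_i$ acts by a multiple of the Fourier transform in $x_i$, taken with respect to $\psi(\pm\Tr(\langle\ ,\ \rangle/\delta))$.
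\end{enumerate}
The signs depend on conventions and play no role.

The group $\SL_r(\cO_p)\ltimes(U\cap\U(L_p))$ lies in $\Ut(L_p)$. It is perfect by the usual commutator relations, since $r\ge3$ and every element of $\cO_p$ of trace zero has the form $\alpha-\overline\alpha$. So it lies in $C_p$. The element $s_{r-1}s_r$ is a product of two conjugate involutions of $\Ut(L_p)$, so it lies in $C_p$ too.

\begin{lemma}\label{lem:local}
If $j\le r-2$, then the space of $C_p$-fixed vectors in $\omega_p$ is the sum of the $\omega_p(K)$ over the unimodular lattices $K\subset W_p$.
\end{lemma}

\begin{proof}
Let $\varphi$ be fixed by $C_p$. The tuples $x$ that generate a lattice of full rank are dense in $W_p^r$, so $\varphi$ is determined by its values on them. Since $r>j$, two tuples generating the same lattice $M$ differ by an element of $\SL_r(\cO_p)$. By (a), the value of $\varphi$ depends only on $M$; call it $\varphi[M]$.

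If $K$ is unimodular, then $\varphi[K]\in\omega_0(K)$ by (c). As $\varphi$ has compact support, only finitely many of these values are non-zero. Subtract $\sum_K\mathbf 1_{K^r}\otimes\varphi[K]$ from $\varphi$. By Lemma~\ref{lem:scalar} and \eqref{eq:lattice}, the difference is still fixed by $C_p$. No unimodular lattice properly contains another, so we may now assume that $\varphi[K]=0$ for all unimodular $K$. We must show that $\varphi=0$.

If not, choose $M$ maximal with $\varphi[M]\neq0$, and choose generators $x_1,\dots,x_{r-2}$ of $M$. By maximality,
\[
\varphi(x_1,\dots,x_{r-2},y,y')=\mathbf 1_M(y)\mathbf 1_M(y')\,\varphi[M]\qquad(y,y'\in W_p).
\]
Invariance under $s_{r-1}s_r$ and (d) show that $\mathbf 1_{M\times M}$ is proportional to its Fourier transform. Hence $M=M^\vee$, which contradicts $\varphi[M]\ne0$.
\end{proof}

\subsection{Global computation}\label{ss:global}

For a unimodular lattice $K$ in a positive definite space $W$, define
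\[
\cS(K)=\bC[z_{01},\dots,z_{0j}]\otimes\bigotimes_p\omega_p(K_p)\subset\cS(W),
\]
and put $\cS_k(K)=\cS(K)\cap\cS_k(W)$. This is the representation of Subsection~\ref{ss:mainfree}. An isometry $h\in\U(W)(\bQ)$ maps $\cS(K)$ to $\cS(hK)$ and does not change theta series. By Lemma~\ref{lem:scalar}, these theta series are modular for $\Ut(L)$ with a character, and they lie in $M_*(\Gamma_L)$.

\begin{prop}\label{prop:indep}
For $k\le r-1$, the theta series map
\[
\bigoplus_K\cS_k(K)^{\U(K)}\longrightarrow M_k(\Gamma_L)
\]
is injective, where $K$ runs over all isometry classes of positive definite unimodular lattices.
\end{prop}

\begin{proof}
Suppose that $\varphi=(\varphi_K)_K$ is a non-zero element of the kernel. By strong approximation, $\sum_K\theta_{\varphi_K}$ vanishes on $G^1(\bA)$. The same holds for every vector in the $G^1(\bA_\fin)$-module $\mathcal N$ generated by $\varphi$.

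Among the lattices with $\varphi_K\neq0$, choose one of the largest rank $j$, and let $W$ be its ambient space. Then $j\le k\le r-1$. We realise in $W$ all the lattices whose ambient space is isometric to $W$.

\emph{Step 1: separating the lattices.} For each $p$, let $\Omega_p$ be the set of integral Hermitian matrices of size $r$ whose upper left block of size $j$ has unit determinant and is a Gram matrix of $W_p$. This set is compact and open. Let $\Pi_p$ be multiplication by $\mathbf 1_{\Omega_p}(T(x))$. By (b) and Fourier inversion, $\Pi_p$ is given by a compactly supported measure on the centre of $U$, so it preserves $\mathcal N$.

The operator $\Pi_p$ annihilates the Weil representation of any space of dimension less than $j$, and of any space of dimension $j$ that is not isometric to $W$ at $p$. On a vector as in \eqref{eq:lattice}, it restricts the support to those $x\in K_p^r$ for which $x_1,\dots,x_j$ is a basis of $K_p$. The proportion of such $x$ is positive and independent of $K_p$.

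Put $\Pi_S=\prod_{p\in S}\Pi_p$ for a finite set $S$ of primes. For unimodular $K,K'\subset W$, and for $u\in\cS(K)$ and $u'\in\cS(K')$, it follows that
\begin{equation}\label{eq:cut}
(\Pi_Su,\Pi_Su')=
\begin{cases}
c_S\,(u,u')&\text{if }K_p=K'_p\text{ for all }p\in S,\\
0&\text{otherwise,}
\end{cases}
\end{equation}
with a constant $c_S>0$. By the Hasse principle, for large $S$ we have
\[
\varphi^S:=\Pi_S\varphi=\sum_{K\subset W}\Pi_S\varphi_K .
\]

\emph{Step 2: for large $S$, the function $\theta_{\varphi^S}$ vanishes on all of $G(\bA)$.} Let $p\in S$, and let $\alpha\in\cO_p$ be invertible in $E\otimes\bQ_p$. Let $m_\alpha$ be the element of $\GL_r$ that acts, up to a scalar, by the substitution $x_r\mapsto\alpha^{-1}x_r$. As an element of $G(\bQ_p)$ it has determinant $(\alpha/\overline\alpha)^{\pm1}$. By Hilbert's Theorem~90, these determinants exhaust $\U(1)(\bQ_p)$.

Since $r>j$, the effect of $m_\alpha$ on $\Pi_S\varphi_K$ is to replace the condition $x_r\in K_p$ by $x_r\in\alpha K_p$, up to a scalar independent of $K$. On the support of $\Pi_S\varphi_K$, the new condition says that $\langle x_r,x_i\rangle\in\alpha\cO_p$ for $i\le j$. This is a condition on $T(x)$ that does not involve $K$. By (b), any product of such elements $m_\alpha$ over $p\in S$ therefore maps $\varphi^S$ into $\mathcal N$.

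For large $S$, the vector $\varphi^S$ is an eigenvector of $\U(1)\times\U(n)$ and of $\prod_{p\notin S}\U(L_p)$. The class number of the torus $\U(1)$ is finite. So, again for large $S$, these groups and the $m_\alpha$ with $p\in S$ represent every class of $G(\bQ)G^1(\bA)\backslash G(\bA)$. This proves the assertion.

\emph{Step 3: the inner product.} We have $2j<n+1$, so \eqref{eq:rallis} applies to $\varphi^S$. The operator $\Pi_S$ commutes with $\U(W)$. By Step~2 and \eqref{eq:cut},
\[
0=\sum_{K,K'\subset W}\ \sum_{\substack{h\in\U(W)(\bQ)\\ hK_p=K'_p\ (p\in S)}}(\omega(h)\varphi_K,\varphi_{K'}).
\]
The outer sum is finite, and the inner sum converges absolutely even without the conditions at $S$. Let $S$ increase to the set of all primes. Only the terms with $hK=K'$ survive, and then $K=K'$ and $h\in\U(K)$. Hence $\sum_{K\subset W}|\U(K)|\,\|\varphi_K\|^2=0$, which contradicts the choice of $W$.
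\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

A positive definite lattice is the orthogonal sum of a uniquely determined set of indecomposable sublattices. This is the theorem of Eichler and Kneser \cite{Kn54}, whose proof applies unchanged to Hermitian lattices. If $K\cong\bigoplus_iK_i^{m_i}$ with the $K_i$ indecomposable and pairwise non-isometric, it follows that $\U(K)=\prod_i\U(K_i)\wr\mathfrak S_{m_i}$. Since $\cS(K\oplus K')=\cS(K)\otimes\cS(K')$, and permutations act without signs, we obtain
\[
\cS(K)^{\U(K)}=\bigotimes_i\Sym^{m_i}\bigl(\cS(K_i)^{\U(K_i)}\bigr).
\]
Thus the part of weight $k$ of $\Sym(\cG_L)$ is $\bigoplus_K\cS_k(K)^{\U(K)}$. As theta series are multiplicative, the map in the theorem is that of Proposition~\ref{prop:indep}. It is therefore injective.

Let $k\le r-3$ and $F\in M_k(\Gamma_L)$. Since $r\le n/2$, Theorem~\ref{thm:A} writes $F$ as a finite sum of theta series of vectors $\varphi_W\in\cS_k(W)$ with $\dim W\le k$. Because $\Gamma_L$ is dense in $C$, translating all the $\varphi_W$ by an element of $C$ does not change this sum. After averaging, each $\varphi_W$ is fixed by $C$.

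Apply Lemma~\ref{lem:local} at the finitely many primes where $\varphi_W$ is not the standard unramified vector. It shows that $\varphi_W$ is a finite sum of vectors in spaces $\cS_k(K)$ with $K\subset W$ unimodular. Averaging each of these over $\U(K)$ does not change its theta series. Hence $F$ is in the image. \qed

\section{Applications}\label{sec:app}

We continue to assume that $D$ is odd.

\subsection{Periodicity of dimensions}

The covolume of $\U(L\oplus\langle-1\rangle^m)$ grows faster than exponentially in $m$, as one sees from the volume formula of \cite{MO}. The spaces of modular forms of a fixed weight do not grow at all.

\begin{cor}
Fix $L$ and $k$, and put $L^{(m)}=L\oplus\langle-1\rangle^m$. Then $\dim M_k(\Gamma_{L^{(m)}})$ is a periodic function of $m$ in the range $n+m\ge 2k+6+\lambda(L)$.
\end{cor}

\begin{proof}
Adding a summand $\langle-1\rangle$ to $L$ tensors $\cS(K)$ with a line. This line is spanned by the vacuum vector times the lattice vector in the Weil representation of $\langle-1\rangle\otimes K$. The finite group $\U(K)$ acts on it by a character $\varepsilon_K$ that does not depend on $L$. Only the finitely many $K$ of rank at most $k$ contribute in weight $k$. By Theorem~\ref{thm:B}, the least common multiple of the orders of their characters $\varepsilon_K$ is a period.
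\end{proof}

\begin{cor}
Let $E=\bQ(\sqrt{-3})$ and $L=\langle1\rangle\oplus\langle-1\rangle^n$ with $n\ge16$. Define $k_0\in\{1,\dots,6\}$ by $k_0\equiv2-n\pmod 6$. For $1\le k\le5$, the space $M_k(\Gamma_L)$ is a line if $k_0$ divides $k$, and is zero otherwise.
\end{cor}

\begin{proof}
The only indecomposable unimodular lattice of rank at most $5$ is $K=\cO_E$ \cite{Fe78}. For each of the $n+1$ summands of $L$, the vacuum vector times the lattice vector is a Gaussian times either the Weierstrass function $\sigma$ of $\cO_E$ or its complex conjugate. The positive summand has the opposite complex structure to the others. We have $\sigma(\zeta u)=\zeta\sigma(u)$ for $\zeta\in\cO_E^\times$, and multiplication by $z_{01}$ acts as covariant differentiation in the positive variable. Hence $\zeta$ acts on $\cS_{1+d}(K)$ by $\zeta^{\pm(1-d-n)}$. So $K$ gives one generator in each positive weight congruent to $2-n$ modulo $6$, and no others. The claim follows from Theorem~\ref{thm:B}.
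\end{proof}

\subsection{The number of generators}

By Theorem~\ref{thm:B}, a minimal system of homogeneous generators of $M_*(\Gamma_L)$ has exactly $\dim(\cG_L)_k$ members of weight $k$ for each $k\le r(L)-3$. There are no relations in these weights.

Let $L$ be unimodular, and fix an indecomposable $K$ of rank $j$. A given character of $\U(K)$ occurs $(1+o(1))\,d^j/(j!\,|\U(K)|)$ times in the polynomials of degree at most $d$. As $n\to\infty$, the lattice $K$ therefore contributes
\[
(1+o(1))\,\frac{(n/2)^j}{j!\,|\U(K)|}
\]
generators. A free algebra has only $n+1$ generators, and a single $K$ with $j\ge2$ exceeds this number for large $n$. For these groups, the non-freeness proved in \cite{MO} is thus visible as a surplus of generators, in weights where no relation has yet appeared.

\end{document}
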